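# The homotopy type of the space of positive scalar curvature metrics depends only on the fundamental class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a dimension $d\ge5$ and a normal 2-type. We prove that the homotopy type of the space of positive scalar curvature metrics on a closed $d$-manifold of that type depends only on its fundamental class in the twisted homology, or twisted connective $K$-homology, of its fundamental group. This extends the theorems of Ebert and Wiemeler to all fundamental groups and settles their open case $d=8$. The proof also establishes Stolz's conjecture on the existence of such metrics on almost spin manifolds.

## 1. Introduction

Let $\mathcal R^+(M)$ be the space of metrics of positive scalar curvature (psc) on a closed connected manifold $M$, and let $\pi=\pi_1M$. The normal 2-type of $M$ is a fibration
$$\xi\colon B=B\pi\times^h_K BO\longrightarrow BO .$$
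If the universal cover is not spin ($M$ is *totally non-spin*), then $K=K(\mathbb Z/2,1)$. If it is spin ($M$ is *almost spin*), then $K=K(\mathbb Z/2,1)\times K(\mathbb Z/2,2)$. The map $BO\to K$ is $w_1$ or $(w_1,w_2)$, and $\tau\colon B\pi\to K$ records these classes for the normal bundle of $M$ [HJ, §2].

Call a closed $\xi$-manifold *full* if its map to $B$ is 2-connected. The fundamental class defines a homomorphism
$$o\colon\Omega_d^\xi\longrightarrow
\begin{cases}H_d(B\pi;\mathbb Z^\tau)&\text{in the totally non-spin case,}\\ ko_d(B\pi;\tau)&\text{in the almost spin case.}\end{cases}$$
For spin manifolds this is the Atiyah–Bott–Shapiro map $\alpha\colon\Omega_d^{\rm Spin}(B\pi)\to ko_d(B\pi)$.

### Previous results

Let $d\ge5$ throughout.

* Bordant full $\xi$-manifolds have homotopy equivalent spaces $\mathcal R^+$ (Chernysh [Ch], Walsh [W1], Ebert–Frenck [EF, Theorem 1.5]).
* Building on work of Kordaß, Ebert and Wiemeler [EW] proved $\mathcal R^+(M)\simeq\mathcal R^+(S^d)$ for simply connected spin psc manifolds. For simply connected non-spin manifolds and $d\ne8$, they proved $\mathcal R^+(M)\simeq\mathcal R^+(W^d)$, where $W^d$ is the nontrivial linear $S^{d-2}$-bundle over $S^2$.
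* They conjectured that psc $d$-manifolds of the same normal 2-type always have homotopy equivalent spaces $\mathcal R^+$. They also proved this for spin manifolds when $\pi$ is torsion-free, satisfies the strong Novikov conjecture, and $B\pi$ is stably a wedge of spheres.
* For spin and for totally non-spin manifolds, the *existence* of a psc metric depends only on $o[M]$ (Stolz, Jung, Führing; see [S2, RS, Fü]). Stolz conjectured in 1995 that $o[M]=0$ implies existence for all almost spin manifolds. Hebestreit and Joachim [HJ] proved a twisted Anderson–Brown–Peterson splitting as a step towards this.

### New results

**Theorem A.** *Let $\xi$ be any normal 2-type, and let $M_0,M_1$ be full $\xi$-manifolds of dimension $d\ge5$. If $o[M_0]=o[M_1]$, then*
$$\mathcal R^+(M_0)\simeq\mathcal R^+(M_1).$$
*If $o[M_0]=0$, these spaces are nonempty.*

In the almost spin case, the last sentence is Stolz's conjecture. For $\pi=1$, Theorem A gives both main theorems of [EW] and removes the exception.

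**Corollary B.** *Every closed simply connected non-spin manifold $M$ of dimension $d\ge5$ satisfies $\mathcal R^+(M)\simeq\mathcal R^+(W^d)$. In particular, $\mathcal R^+(\mathbb{CP}^2\times\mathbb{CP}^2)\simeq\mathcal R^+(W^8)$.*

**Corollary C.** *The Ebert–Wiemeler conjecture holds in dimension $d\ge5$ for:*

1. *totally non-spin manifolds with $H_d(B\pi;\mathbb Z^\tau)=0$, for example when $\operatorname{cd}\pi<d$;*
2. *totally non-spin manifolds with $\pi=\mathbb Z/2$, and orientable ones with $\pi$ finite of periodic cohomology;*
3. *spin manifolds for which $ko_d(B\pi)\to KO_d(C^*\pi)$ is injective, for example when $\operatorname{cd}\pi\le d+4$ and the real assembly map is injective.*

The conjecture also holds for every normal 2-type after one stabilisation.

**Theorem D.** *Let $M_0,M_1$ be closed connected psc manifolds of the same dimension and normal 2-type. Then $\mathcal R^+(M_0\times Y)\simeq\mathcal R^+(M_1\times Y)$ for every closed connected manifold $Y$ of dimension at least $4$.*

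We do not prove the unrestricted Ebert–Wiemeler conjecture.

### Method

Psc $\xi$-manifolds, modulo isotopy and Gromov–Lawson surgery, form a monoid. Adding a unit of this monoid does not change the homotopy type of $\mathcal R^+$ (§3). A surgery on a manifold of dimension at least $4$ has codimension at least $3$ in one of its two directions. Hence manifolds that are locally fibred with psc fibres, over bases of dimension at least $4$, are units (§4). In §5 we show that every class in $\ker o$ contains a unit.

Surgery maps and the resulting multiplication were studied by Frenck [F1, F2]. We prove directly what we need, including the case $d=5$.

## 2. Surgery maps and rotational metrics

Metrics are products near boundaries, and $\mathcal R^+(X)_h$ is the space of psc metrics with boundary value $h$. "Equivalence" means weak homotopy equivalence. For closed manifolds this implies homotopy equivalence, since $\mathcal R^+$ is open in a Fréchet space.

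A *torpedo metric* of radius $\delta$ on $D^q$ is a smooth metric $dr^2+a(r)^2g_{S^{q-1}}$ with $a$ concave, $a=\delta$ near the boundary, and scalar curvature at least $(q-1)(q-2)/\delta^2$. A *connection torpedo metric* on a disc bundle is the metric determined by a base metric, a metric connection and a torpedo metric on the fibre.

For $p+q=d+1$, put $A=S^{p-1}\times D^q$ and $A'=D^p\times S^{q-1}$. The *standard pair* of metrics on $A$ and $A'$ consists of the products of unit round metrics and fixed torpedo metrics of radius $1$. We use two known results [Ch, EF].

* **(F1)** The restriction $\mathcal R^+(X)\to\mathcal R^+(\partial X)$ is a Serre fibration.
* **(F2)** If $q\ge3$ and $A$ is embedded in the interior of $X$, then the inclusion into $\mathcal R^+(X)_h$ of the metrics that are standard on $A$ is an equivalence.

Replacing $A$ by $A'$ is a *surgery of index $p$*. For $p\le d-2$, (F2) gives a *surgery map* $\mathcal R^+(X)_h\to\mathcal R^+(X')_h$ in the homotopy category. It is an equivalence when $3\le p\le d-2$. Surgery maps are compatible with isotopies of the embedding, and disjoint surgeries commute.

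Lifting paths of boundary metrics by (F1) gives the following criterion.

* **(F3)** Suppose psc metrics $g$ on $X$ and $g'$ on $X'$ agree outside $A$ and $A'$. Suppose $(g|_A,g'|_{A'})$ can be joined to the standard pair through pairs of psc metrics with equal boundary values. Then the surgery map sends the component $[g]$ to $[g']$.

### Rotational metrics

Let $V\to Z$ be a Euclidean vector bundle of rank $n+1\ge3$ over a compact manifold. Let $F\colon Z\to\mathbb R$ have $0$ as a regular value. All data are taken to be of product form near $\partial Z$. Put $Q=\{F\ge0\}$, call $\{F=0\}$ its *axis*, and set
$$X(Q)=\{v\in V_z : z\in Z,\ |v|^2=F(z)\}.$$

A metric on $X(Q)$ is *rotational* if it is the restriction of
$$b+u\,|\nabla v|^2,$$
where $b$ is a symmetric 2-tensor on $Q$, $u>0$ is a smooth function on $Q$, and $\nabla$ is a metric connection on $V$.

Rescaling $v$ shows that this notion does not depend on the defining function $F$. Positive definiteness does not depend on $\nabla$, so linear interpolation of $(b,u,\nabla)$ joins any two rotational metrics. When $V$ is trivial, every $O(n+1)$-invariant metric is rotational, by Whitney's theorem on smooth even functions.

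Off the axis, a rotational metric is a warped connection metric $g=g_Q+f^2g_{S^n}$ with $f^2=uF$. The metric $g_Q$ extends to the smooth metric $b+u\,dr^2$ on the double $\{r^2=F\}$. Its scalar curvature $S_Q$ is therefore bounded. O'Neill's formula [Be, 9.37] gives
$$\operatorname{scal}g=S_Q+n(n-1)\frac{1-|df|^2}{f^2}-2n\frac{\Delta f}{f}-f^2\Phi. \tag{1}$$
Here $\Delta=\operatorname{div}\operatorname{grad}$, and $\Phi\ge0$ depends only on $g_Q$ and the curvature of $\nabla$. Call $g$ *thin* if
$$\operatorname{scal}g>0\qquad\text{and}\qquad S_Q+n(n-1)/f^2\ge0 .$$

Attaching a handle of index $p$ to the interior of the axis changes $X(Q)$ by a surgery of index $p$ and codimension at least $n+1$. Indeed, in a Morse chart $F=c+|x|^2-|y|^2$ with $x\in\mathbb R^p$, and $X(Q)$ is the quadric
$$|v|^2+|y|^2-|x|^2=c,$$
where $c$ passes through $0$. This surgery is $O(n+1)$-equivariant. Its standard pair is rotational, and it is thin because $S_Q\ge0$.

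**Lemma 2.1.** *Let $Q'$ be obtained from $Q$ by successively attaching handles to the interior of the axis, with $V$ defined over $Q'$. Let $g$ and $g'$ be thin rotational metrics on $X(Q)$ and $X(Q')$ with the same data near the boundary. Then the composite surgery map sends $[g]$ to $[g']$.*

*Proof.* We use a Cheeger deformation. For any rotational metric $g$ and $t\ge0$, put $s=(1+tf^2)^{-1}$, and replace $f$ by $f_t=f\sqrt s$. The result is smooth and rotational, since it equals
$$g_t=g-\frac{tu^2}{1+tuF}\Bigl(F|\nabla v|^2-\tfrac14\,dF^2\Bigr).$$
As a function of $f$, the quantity $f_t$ is concave with derivative $s^{3/2}$. Hence
$$\frac{|df_t|^2}{f_t^2}\le s\frac{|df|^2}{f^2},\qquad \frac{\Delta f_t}{f_t}\le s\frac{\Delta f}{f}.$$
Formula (1) then gives
$$\operatorname{scal}g_t\ \ge\ s\operatorname{scal}g+(1-s)S_Q+n(n-1)\frac{s^{-1}-s}{f^2}.$$
The last fraction is at least $t$, and it is also at least $(1-s)/f^2$. By continuity across the axis, we obtain:

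(a) in any compact family of rotational metrics, $g_t$ has psc for all large $t$;

(b) if $g$ is thin, then $g_t$ has psc for all $t\ge0$.

For each handle, choose rotational metrics before and after the surgery that form the standard pair and agree elsewhere. Give them the prescribed data near the boundary. They need not have psc. Together with $g$ and $g'$, this puts two metrics on each manifold in the sequence. Join these two by linear interpolation.

Now apply the deformation at one large time $T$. By (a), the interpolating paths become psc isotopies relative to the boundary. By (b) for the standard pairs, and by (F3), each surgery map sends the deformed metric before the surgery to the deformed metric after it. So the composite sends $[g_T]$ to $[g'_T]$.

Finally, by (b), $g_t$ and $g'_t$ are psc paths over the same path of boundary metrics. Surgery maps commute with restriction to the boundary, and hence with fibre transport in (F1). The claim follows. ∎

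The next lemma decomposes a surgery along a submanifold into ordinary surgeries.

**Lemma 2.2.** *Let $Z$ be a compact Riemannian manifold with possibly empty boundary $Y$. Let $V\to Z$ be a Euclidean bundle of rank at least $3$ with a metric connection. Let $g$ be a connection torpedo metric of radius $\delta$ on $D(V|_Y)$, and let $g'$ be the connection metric on $S(V)$ with round fibres of radius $\delta$, both built from these data. If both have psc, then a sequence of surgeries of codimension at least $3$, with trace $D(V)$, sends $[g]$ to $[g']$.*

*Proof.* Let $Q$ be a collar of $Y$, with its inner boundary as axis. Build $Q'=Z$ from $Q$ by attaching handles. Then $X(Q)=D(V|_Y)$ and $X(Q')=S(V)$.

By (1), $\operatorname{scal}g_Z+n(n-1)/\delta^2>0$, so $g'$ is thin. For $g$ we have $S_Q=\operatorname{scal}g_Y$ and $f\le\delta$, so $g$ is thin too. Apply Lemma 2.1. ∎

We also recover a form of Walsh's cancellation theorem [W2].

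**Lemma 2.3.** *A cancelling pair of surgeries of indices $p$ and $p+1\le d-2$ induces an equivalence.*

*Proof.* Here "cancelling" means that the second attaching sphere meets the first belt sphere transversely in one point. After an isotopy and an orthogonal reparametrisation, the second attaching region meets $A'$ in the standard $D^p\times D^{q-1}$. The remainder of that region, together with $A$, forms a disc. Thus every cancelling pair is a copy of one model pair in $D^d$.

Write $D^d=X(Q)$, where $Q$ is a half-disc of dimension $d-2$ and $V$ is trivial of rank $3$. We may take the model pair to come from a cancelling pair of handles on $Q$. Then $Q'\cong Q$ relative to the outer boundary.

By Lemma 2.1, the torpedo metric on $D^d$ is sent to the torpedo metric. So on metrics that are standard on the disc, the composite surgery map is homotopic to the inclusion. By (F2), it is an equivalence. ∎

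## 3. Units

Fix $\xi$ and $d\ge5$. An *arrow* between closed $d$-dimensional $\xi$-manifolds is a finite sequence of $\xi$-diffeomorphisms and $\xi$-surgeries of index at most $d-2$. It induces a surgery map. An arrow is *low* if all its indices are at most $2$. By surgery below the middle dimension, every closed $\xi$-manifold has a low arrow to a full one.

**Lemma 3.1.** *An arrow $L\to L'$ between full manifolds induces an equivalence.*

*Proof.* First consider a single $\xi$-surgery of index $2$ on a full manifold $L$. The attaching circle dies in $\pi_1B$, so it bounds a disc in $L$. The result of the surgery is therefore full. Since $\pi_2L\to\pi_2B$ is onto, we can choose the disc so that its union with the core is null-homotopic in $B$.

As $d\ge5$, this gives an embedded 2-sphere in the surgered manifold. It has trivial normal bundle and meets the belt sphere once, transversely. Surgery on it has index $3$, so it induces an equivalence. By Lemma 2.3, the surgery of index $2$ induces an equivalence as well.

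Now take a general arrow, with trace $W$. The inclusion $L'\to W$ is 2-connected, so $W$ is connected and $\pi_1W=\pi$. Order the surgeries by index. The level reached after all surgeries of index at most $2$ includes 2-connectedly into $W$, so it is full. The later surgeries induce equivalences. We may therefore assume that the arrow is low, and we induct on the number of handles of index $0$ or $1$.

If there is a 0-handle, then some 1-handle joins a 0-handle to $L$. Move this pair to the front and remove it by Lemma 2.3.

Suppose there is a 1-handle but no 0-handle. Choose a circle that runs once over it and closes up in $L$. Since $\pi_1L\to\pi$ is onto, we can make this circle null-homotopic in $B$. By general position it misses all other attaching regions, so it survives in $L'$. Append a $\xi$-surgery on it, which induces an equivalence by the first part. The new handle cancels the 1-handle, and this pair can be moved to the front and removed.

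When only surgeries of index $2$ remain, the first part finishes the proof. ∎

**Lemma 3.2.** *Given arrows $M\to L$ and $M\to L'$ with $L,L'$ full, there is an equivalence $\mathcal R^+(L)\simeq\mathcal R^+(L')$ compatible with the two surgery maps.*

*Proof.* It suffices to compare each arrow with one low arrow, so assume that $M\to L$ is low. A sphere of dimension at most $1$ can be made disjoint from a sphere of dimension at most $d-3$. The two surgeries can then be performed in either order. Repeating this gives arrows $L\to N$ and $L'\to N$ for which the square of surgery maps commutes. Extend $N$ by a low arrow to a full manifold and apply Lemma 3.1. ∎

Consider pairs $(M,g)$, where $M$ is any closed $d$-dimensional $\xi$-manifold and $g$ has psc. Let $\sim$ be the equivalence relation generated by declaring $(M,g)\sim(M',g')$ whenever some arrow sends $[g]$ to $[g']$. The classes form a commutative monoid under disjoint union.

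We say that $M$ *carries a unit* if some $(M,g)$ is invertible in this monoid. The bordism classes of such manifolds form a subgroup $\mathcal U\subset\Omega_d^\xi$.

**Proposition 3.3.** *If $L_0,L_1$ are full and $[L_1]-[L_0]\in\mathcal U$, then $\mathcal R^+(L_0)\simeq\mathcal R^+(L_1)$. If $[L_0]\in\mathcal U$, then $\mathcal R^+(L_0)\ne\emptyset$.*

*Proof.* For $x=(M,g)$ and a full $L$, choose an arrow $L\sqcup M\to L'$ with $L'$ full. Define
$$\phi_x\colon\mathcal R^+(L)\xrightarrow{\ \sqcup\, g\ }\mathcal R^+(L\sqcup M)\longrightarrow\mathcal R^+(L').$$
By Lemma 3.2, up to postcomposition with an equivalence, $\phi_x$ depends only on $L$ and the class of $x$. A composite $\phi_y\phi_x$ is a choice of $\phi_{x+y}$, and $\phi_0$ is an equivalence.

Suppose $x+y=0$, and form three consecutive maps $\phi_x,\phi_y,\phi_x$ starting at $L_0$. Both twofold composites are equivalences, so all three maps are. The first one ends at a full manifold in the class $[L_0]+[M]$. Bordism invariance [EF, Theorem 1.5] now gives the first claim.

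For the second claim, apply a low arrow to a psc representative to make it full, and use bordism invariance again. ∎

## 4. Three sources of units

All statements in this section hold for arbitrary $\xi$-structures on the $d$-manifolds involved.

**Lemma 4.1.** *Let psc manifolds $(M,g)$ and $(M',g')$ be the ends of a $\xi$-cobordism consisting of one generalised handle $P\times D^p\times D^q$, with $P$ closed and $p+q\ge5$. Suppose the metrics agree outside the surgery regions, and on those regions they are the product of one metric on $P$ with the standard pair. Then $(M,g)\sim(M',g')$.*

*Proof.* Reversing the cobordism if necessary, assume $q\ge3$. Apply Lemma 2.2 with $Z=P\times D^p$ and $V$ trivial of rank $q$. ∎

### Fibre bundles

**Proposition 4.2.** *Let $E^d\to Y$ be a bundle of closed manifolds whose structure group is a compact group of isometries of a psc fibre $P$. If $\dim Y\ge4$, then $E$ carries a unit.*

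*Proof.* Regard $Y\times[0,1]$ as a cobordism from $Y\sqcup Y$ to $\emptyset$. Decompose it into handles and pull back the bundle. Over each level we get a $\xi$-hypersurface in $E\times[0,1]$. Its connection metrics with sufficiently small fibres have psc, and they all lie in one isotopy class.

At each handle, choose base metrics that form the standard pair, and a connection that is trivial over the handle. Lemma 4.1 shows that consecutive levels are equivalent. Hence $E\sqcup\overline E\sim\emptyset$. ∎

### Local products

Let $(P_i,g_i)$, $1\le i\le k$, be closed psc manifolds, and put $P_I=\prod_{i\in I}P_i$. The following is a variant of Führing's notion [Fü]. A *patchwork* is a closed manifold $N$ with a smooth partition of unity $r_1,\dots,r_k$ such that the sets $U_I=\bigcap_{i\in I}\{r_i>0\}$ satisfy:

1. There are decompositions $U_I=P_I\times B_I$. For $J\subset I$, the inclusion $U_I\subset U_J$ is the product of $\mathrm{id}_{P_J}$ and an open embedding $P_{I\setminus J}\times B_I\to B_J$.
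2. On $U_I$, every $r_j$ is pulled back from $B_I$.
3. The sets $\{r_i=r_j>0\}$, for $i\ne j$, are nowhere dense.

**Proposition 4.3.** *If $\dim P_i\le d-4$ for all $i$, then every $d$-dimensional patchwork $N$ carries a unit.*

*Proof.* Pull the structure back to $W=N\times[0,1]$, keeping the notation. Put
$$r=\max_i r_i,\qquad W_i=\{r_i=r\},\qquad O_i(\varepsilon)=\{r_i>r-\varepsilon\}.$$
For $\varepsilon<1/k$, the sets $O_i(\varepsilon)$ are relatively compact in $U_i$. They form a neighbourhood basis of $W_i$.

*Step 1: a Morse–Bott function.* We construct $H\colon W\to[0,\infty)$, with regular level $H^{-1}(0)=\partial W$, such that:

* near $W_i$, the function $H$ is pulled back from $B_i$;
* $H$ has no critical point on $W_i\cap W_j$ for $i\ne j$;
* its critical points in $W_i$ are nondegenerate on $B_i$, and all critical values are distinct.

Start with $H(x,t)=t(1-t)$. Let $S_I$ be the set of points that lie in $W_i$ exactly for $i\in I$. Treat these sets in order of decreasing $|I|$.

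The closure of $S_I$ lies in $\bigcup_{J\supset I}S_J$. By induction, the critical points in $S_I$ therefore form a compact set $P_I\times C$. Near this set, $H$ is a function on $B_I$. Perturb that function slightly so that it is Morse near $C$, using a compactly supported perturbation that avoids $\partial W$ and all $W_j$ with $j\notin I$.

If $|I|\ge2$, condition 3 lets us move the resulting critical points off $S_I$ by a small diffeomorphism. A sufficiently small perturbation creates no other critical points on $S_I$, and the sets already treated are untouched. Finally, separate the critical values.

*Step 2: preferred metrics.* Fix $\varepsilon<1/(2k)$ so small that $H$ is pulled back from $B_i$ on $O_i(2\varepsilon)$, and the critical points in $W_i$ avoid $\overline{O_j(2\varepsilon)}$ for $j\ne i$.

Call a closed hypersurface $Y\subset W$ *invariant* if each $Y\cap O_i(2\varepsilon)$ is a union of $P_i$-fibres. Regular levels of $H$ are invariant. Call a metric on $W$ or $Y$ *adapted* if, on each $O_i(\varepsilon)$, it is the product of $g_i$ with a metric on the base. Adapted metrics form a convex set.

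Using products of cut-off functions of the differences $r_i-r_j$, choose functions $\beta_i,\rho_i$ with values in $[0,1]$ such that:

* $\beta_i=1$ on $O_i(\varepsilon)$ and $\operatorname{supp}\beta_i\subset O_i(2\varepsilon)$;
* $\rho_i=1$ on $W_i$ and $\operatorname{supp}\rho_i\subset O_i(\varepsilon)$.

Glue the metrics $\bigoplus_{i\in I}g_i\oplus g_{B_I}$, with $g_{B_I}$ arbitrary, using the partition of unity $\prod_{i\in I}\beta_i\prod_{j\notin I}(1-\beta_j)$. This gives an adapted metric on $W$. It restricts to an adapted metric on each invariant hypersurface.

We collapse the factors exponentially, as in the Cheeger–Gromov theory of F-structures. For an adapted metric $g$ on $Y$, put
$$g^\lambda=g+\sum_i(e^{-2\lambda\rho_i}-1)\,g_i .$$
Near a point $x$, this is a multiply warped product with fibres the $P_i$ for which $x\in\operatorname{supp}\rho_i$. With $n_i=\dim P_i$ and $\sigma=\sum n_i\rho_i$, we have
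$$\operatorname{scal}g^\lambda=\operatorname{scal}g+\sum_i(e^{2\lambda\rho_i}-1)\operatorname{scal}g_i+2\lambda\Delta\sigma-\lambda^2\Bigl(|d\sigma|^2+\sum_in_i|d\rho_i|^2\Bigr).$$
At every point some $\rho_i$ equals $1$. Thus $\operatorname{scal}g^\lambda\ge c_1e^{2\lambda}-c_2(1+\lambda^2)$ with $c_1>0$, uniformly in compact families.

So each invariant hypersurface has a preferred isotopy class of psc metrics. This class is preserved by isotopies through invariant hypersurfaces.

*Step 3: critical levels.* Let $c$ be a critical value, with critical manifold $P_i\times\{b\}$. Choose a Morse chart $D$ at $b$ such that $P_i\times D$ misses $O_j(2\varepsilon)$ for all $j\ne i$. Let $\chi$ be a radial bump function on $D$, equal to $1$ near $b$.

For small $\delta>0$, the hypersurfaces $Y_\pm=\{H=c\pm\delta\chi\}$ are isotopic to $H^{-1}(c\pm\delta)$ through invariant hypersurfaces. They coincide outside $P_i\times D$. Inside it, they differ by a handle $P_i\times D^p\times D^q$ with $p+q=d+1-n_i\ge5$.

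Restrict an adapted metric of $W$ to $Y_\pm$, and change the base metrics inside $D$ so that they form the standard pair and agree elsewhere. On $P_i\times D$ we have $\rho_i=1$, and all other $\rho_j$ vanish. Hence Lemma 4.1 applies to the collapsed metrics.

Passing all critical levels gives $N\sqcup\overline N\sim\emptyset$. ∎

### Unions of two disc bundles

The next result parallels the splittings of [EW], but allows one bundle to have rank $2$.

**Proposition 4.4.** *Let $N^d=D(V_0)\cup D(V_1)$, where $V_i\to C_i$ are bundles over closed manifolds, of ranks $q_0\ge3$ and $q_1\ge2$. Suppose $N$ has a psc metric that is a connection torpedo metric on each piece. Then $N$ carries a unit.*

*Proof.* Apply Lemma 2.2 with $Z=C_0\times[0,1]$, inside $N\times[0,1]$. It shows that $N\sqcup\overline N$ is equivalent to the double of $D(V_1)$ with a cylinder inserted. This double is $S(V_1\oplus\mathbb R)$, and as a $\xi$-manifold it bounds $D(V_1)\times[0,1]\cong D(V_1\oplus\mathbb R)$.

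It carries a connection metric with fibre $\gamma=dr^2+a(r)^2g_{S^{q_1-1}}$, where $a$ is concave on $[0,\ell]$. After scaling the fibre by $\varepsilon\le1$, the scalar curvature is
$$\operatorname{scal}g_{C_1}+\varepsilon^{-1}\operatorname{scal}\gamma-\varepsilon a^2\Phi .$$
This stays positive as $\varepsilon$ decreases, because $\operatorname{scal}\gamma\ge0$.

Now interpolate linearly from $a$ to $(\ell/\pi)\sin(\pi r/\ell)$. By concavity, the fibre metrics have nonnegative curvature. If $q_1\ge3$, they have positive scalar curvature. If $q_1=2$, positivity on the original cylindrical part shows that $\operatorname{scal}g_{C_1}>0$. In both cases the interpolation has psc for small $\varepsilon$.

The fibres are now round. Lemma 2.2 with $Z=C_1$ shows that the result is equivalent to $\emptyset$. ∎

From now on, an *$\mathbb{HP}^2$-bundle* has structure group $PSp(3)$.

**Corollary 4.5.** *The following closed $d$-manifolds carry units:*

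1. *$\mathbb{CP}^n$-bundles, $n\ge2$, with structure group generated by complex conjugation, including products;*
2. *$\mathbb{HP}^2$-bundles;*
3. *space forms $S(E_0\oplus E_1)/\Gamma$, where $E_0,E_1$ are orthogonal representations with $\dim E_0\ge3$ and $\dim E_1\ge2$.*

*Proof.* Let $\mathbb K=\mathbb C$ or $\mathbb H$, let $k=\dim_{\mathbb R}\mathbb K$, and let $n\ge2$. Write
$$\mathbb{KP}^n=D^{kn}\cup\bigl(S^{kn-1}\times_{S^{k-1}}D^k\bigr).$$
Give the first piece a torpedo metric of radius $1$. Give the second the connection torpedo metric of radius $1$ built from the Fubini–Study metric and the Hopf connection. Both boundary metrics are the unit round metric.

On the second piece the scalar curvature is $\operatorname{scal}g_{FS}+\operatorname{scal}g_{\rm tor}-a^2\Phi$. This is at least its boundary value, so it is positive. The glued metric is invariant under the group $G$ of Fubini–Study isometries that fix the centre of $D^{kn}$.

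On a bundle with structure group $G$, a connection metric with large base therefore has psc. It is a connection torpedo metric on both disc bundles [EW, §3.1], so Proposition 4.4 applies.

This proves (1), since conjugation fixes a point. It proves (2) when the base has dimension at most $3$: the fibre is 3-connected, so there is a section, which reduces the structure group to $G$. For larger bases use Proposition 4.2.

For (3), split the sphere as $D(E_0)\times S(E_1)\cup S(E_0)\times D(E_1)$, use the standard pair, and apply Proposition 4.4 to the quotient. ∎

## 5. The kernel of the fundamental class

**Theorem 5.1.** *For every normal 2-type and every $d\ge5$, we have $\ker o\subset\mathcal U$.*

It suffices to show that each $x\in\ker o$ has both a 2-power multiple and an odd multiple in $\mathcal U$.

Call a closed psc manifold $P$ *good* if every closed $d$-manifold $P\times Y$ carries a unit, for every $\xi$-structure. By Corollary 4.5, $\mathbb{CP}^n$ for $n\ge2$ and all $\mathbb{HP}^2$-bundles are good. The Milnor hypersurface $H_{a,b}$, for $2\le a\le b$, is a linear $\mathbb{CP}^{b-1}$-bundle over $\mathbb{CP}^a$. It is good by Proposition 4.2.

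We use the following classical descriptions.

* $\Omega^{SO}_*/\text{torsion}=\mathbb Z[P_1,P_2,\dots]$, where $P_i$ has dimension $4i$ and is a disjoint union of copies of $\pm\mathbb{CP}^{2i}$ and $\pm H_{a,b}$. All torsion has order $2$. (Milnor, Wall; see [EW, §6.2].)
* $\Omega_*^{\rm Spin}[\frac12]=\mathbb Z[\frac12][\kappa,P_2,P_3,\dots]$, where $\kappa$ is the K3 surface and $\dim P_i=4i$. Also $ko_*[\frac12]=\mathbb Z[\frac12][\alpha(\kappa)]$. After subtracting multiples of $\kappa^i$, the $P_i$ generate $\ker\alpha$. By [S1, KS], they can then be taken to be $\mathbb{HP}^2$-bundles.

In both cases the $P_i$ are good and have dimension at least $4$.

### 5.1 Away from 2

Here we follow the Baas–Sullivan approach of Jung and Führing.

*Removing the twist.* Let $X$ be the homotopy fibre of $\tau$. The map $X\to B\pi$ is a double cover, preceded in the almost spin case by a fibration with fibre $\mathbb{RP}^\infty$. Invert $2$. In any twisted homology theory, the double cover induces a surjection by the transfer, and the fibration induces an isomorphism.

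Apply this to the fibre of the orientation map. It follows that a 2-power multiple of $x$ comes from an element $y$ in the kernel of
$$\Omega_d^{SO}(X)\to H_d(X),\qquad\text{respectively}\qquad\Omega_d^{\rm Spin}(X)\to ko_d(X).$$
We may replace $X$ by the $(d+1)$-skeleton of a CW model.

*Bordism with singularities.* Let $E_*$ be oriented, respectively spin, bordism with singularities $(P_i)$ and with $2$ inverted. This is a homology theory. Since $(P_i)$ is a regular sequence, its coefficients are $\Omega_*[\frac12]/(P_i)$ [Ba]. We claim that the image $\bar y\in E_d(X)$ is zero.

In the oriented case, $E_*=H_*(-;\mathbb Z[\frac12])$ and the claim is immediate.

In the spin case, Hopkins and Hovey [HH] prove
$$\Omega^{\rm Spin}_*(X)\otimes_{\Omega_*^{\rm Spin}}KO_*\cong KO_*(X).$$
Hence $\kappa^my$ lies in $\sum_i P_i\cdot\Omega_*^{\rm Spin}(X)[\frac12]$ for some $m$. Therefore $\kappa^m\bar y=0$. On coefficients, $\kappa\colon E_j\to E_{j+4}$ is an isomorphism for $j\ge-3$. By induction over skeleta, $\kappa$ is an isomorphism on $E_j(X)$ for $j\ge\dim X-3$. Thus $\bar y=0$.

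*The patchwork.* A 2-power multiple of $y$ is therefore represented by the closed face $\partial_0\mathcal V$ of a compact manifold with corners $\mathcal V\to X$, whose other faces are products $\partial_i\mathcal V=P_i\times\mathcal V(i)$.

These other faces have compatible collars, disjoint from $\partial_0\mathcal V$, with coordinates $t_i\in[0,1)$ ([Ba]; see [Ha, §2]). The collars indexed by $I$ intersect in $P_I\times\mathcal V(I)\times[0,1)^I$. On the $i$-th collar, all collar coordinates are independent of the $P_i$-factor.

Choose a smooth function $\varphi$ with $\varphi(0)=2$, with $\varphi'<0$ on $[0,\frac12)$, and with $\varphi=0$ on $[\frac12,1)$. Put $r_i=\varphi(t_i)$, extended by zero. At each point, the differentials of the nonzero $r_i$ are linearly independent. Hence
$$N=\Bigl\{\sum r_i=1\Bigr\}$$
is a closed hypersurface and a patchwork. It is bordant to $\partial_0\mathcal V$ through $\{\sum r_i\le1\}$.

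If $\dim P_i>d-4$, then $U_i$ meets no other $U_j$, for dimension reasons. So $U_i=P_i\times B_i$ is a union of components of $N$, and it carries a unit because $P_i$ is good. The rest of $N$ carries a unit by Proposition 4.3. Thus a 2-power multiple of $x$ lies in $\mathcal U$.

### 5.2 At 2: the totally non-spin case

Let $\ell\to B\pi$ be the line bundle classified by $\tau$. Then $\Omega^\xi_*$ is the $MSO$-homology of the Thom spectrum of $\ell-1$. Consider the spectral sequence
$$E^2_{p,q}=H_p(B\pi;\Omega_q^{SO}\otimes\mathbb Z^\tau)\Longrightarrow\Omega^\xi_{p+q}.$$
The kernel of $o$ is the part of filtration at most $d-1$. A manifold mapping to the $p$-skeleton represents the cellular cycle given by the transverse preimages of the centres of the $p$-cells.

Let $p+q=d$ with $q>0$. By induction on the filtration, it suffices to represent an odd multiple of each generator of $E^2_{p,q}$ by a manifold that maps to the $p$-skeleton and carries a unit.

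Write $\Omega^{SO}_q$ as a sum of copies of $\mathbb Z$, generated by monomials in the $P_i$, and copies of $\mathbb Z/2$. The Thom map $MSO_{(2)}\to H\mathbb Z_{(2)}$ has a section [Wa, BLP]. So every twisted integral homology class has an odd multiple represented by a manifold.

For a summand $\mathbb Z[P]$, use the products $P\times Y$, where $Y$ represents a class in $H_p(B\pi;\mathbb Z^\tau)$. They carry units because $P$ has a good factor.

Now consider a summand $\mathbb Z/2[P]$ and a class $y\in H_p(B\pi;\mathbb Z/2)$. Let $\mu\to S^1$ be the Möbius bundle. The twisted chain complex of $S^1$ is $\mathbb Z\xrightarrow{2}\mathbb Z$, so
$$H_p(B\pi\times S^1;\mathbb Z^{\ell\otimes\mu})\cong H_p(B\pi;\mathbb Z/2).$$
Hence $y$ is represented by a closed $p$-manifold $Y$ with a map $u\colon Y\to S^1$ and an isomorphism $\det TY\cong\ell\otimes u^*\mu$. We may assume that $Y$ maps to the $p$-skeleton, transversely to the centres of the $p$-cells.

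By Wall [Wa] (see [EW, §6.2]), $[P]$ is represented by a regular fibre of a map $v\colon R^{q+1}\to S^1$ with $\det TR\cong v^*\mu$. Here $R$ can be taken to be a disjoint union of products of Wall's generators. These are even-dimensional complex projective spaces, Dold manifolds, and their mapping tori.

Each generator is a $\mathbb{CP}^n$-bundle as in Corollary 4.5(1), and its map to $S^1$ is constant on the fibres. The same therefore holds for each component of $R$. For generic $z\in S^1$, put
$$N=\{(a,b)\in R\times Y: v(a)u(b)=z\}.$$
The chosen isomorphisms give $\det TN\cong\ell$, so $N$ is a $\xi$-manifold. It is a union of bundles as in Corollary 4.5(1), so it carries a unit.

Over each point of $Y$ that maps to the centre of a $p$-cell, the fibre of $N\to Y$ is a regular fibre of $v$. Its class is $\pm[P]=[P]$. Thus $N$ represents $y\otimes[P]$, as required.

### 5.3 At 2: the almost spin case

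By Corollary 4.5(2), the following result completes the proof of Theorem 5.1.

**Theorem 5.2.** *In the almost spin case, an odd multiple of every element of $\ker o$ is represented by an $\mathbb{HP}^2$-bundle.*

*Proof.* Localise at $2$. Ordinary spectra are regarded as constant spectra over $K$. We use two results.

* **Hebestreit–Joachim [HJ].** There are parametrised spectra $\mathsf M$ and $\mathsf k$ over $K$, with fibres $MSpin$ and $ko$, which are modules over these fibres. The map $o$ is induced by a module map $\alpha_K\colon\mathsf M\to\mathsf k$ over $\alpha$. There is an equivalence $(\alpha_K,p)\colon\mathsf M\to\mathsf k\vee\mathsf F$. Here $\mathsf F$ is a wedge, of finite type, of fibrewise connective covers $\mathsf k\langle m\rangle$ with $m\equiv0,2\pmod 8$ and of constant spectra $\Sigma^mH\mathbb F_2$.
* **Stolz [S1, S2].** Put $\mathcal Y=\Sigma^8BPSp(3)_+$, and let $t\colon\mathcal Y\to MSpin$ be the bordism transfer of the universal $\mathbb{HP}^2$-bundle. Then $\alpha t$ is null. The module extension $T\colon MSpin\wedge\mathcal Y\to MSpin$ lifts to a split surjection of spectra onto the fibre of $\alpha$.

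Let $F$ be the fibre of $\mathsf F$ at the base point. By Stolz's theorem, there is $\sigma\colon F\to MSpin\wedge\mathcal Y$ with $pT\sigma\simeq\mathrm{id}_F$.

The map $t$ also defines $T_K\colon\mathsf M\wedge\mathcal Y\to\mathsf M$. On twisted homology, $T_K$ sends a $\xi$-manifold with an $\mathbb{HP}^2$-bundle to its total space. Since $\alpha_K$ is a module map, $\alpha_KT_K$ is null. It therefore suffices to show that $pT_K$ is surjective on twisted homology. We do so by extending a suitable restriction of $\sigma$ over $K$.

*Step 1: an extension map.* There is a map over $K$
$$e\colon\mathsf k\wedge MSpin\to\mathsf M$$
whose restriction along the unit $S^0\to ko$ in the base fibre is the identity of $MSpin$.

We define $e$ on the summands of the splitting. On the $K$-theory summands, use the module pairing $\mathsf k\wedge ko\langle m\rangle\to\mathsf k$. It lifts to $\mathsf k\langle m\rangle$ by connectivity. On the other summands, use
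$$\mathsf k\wedge H\mathbb F_2\to H\mathbb F_2\wedge H\mathbb F_2\to H\mathbb F_2,$$
where the first map is given by fibrewise $\pi_0$ modulo $2$.

*Step 2: generating cells.* Let $\mathcal A$ be the Steenrod algebra. For each summand $F_a$ of $F$, the module $H^*(F_a;\mathbb F_2)$ is a shift of $\mathcal A\otimes_{\mathcal A(1)}N_a$. For the three kinds of summands, $N_a$ is respectively
$$\mathbb F_2,\qquad \mathcal A(1)/\mathcal A(1)Sq^3,\qquad \mathcal A(1)$$
[ABP]. Choose a finite spectrum $Z_a$ whose cohomology over $\mathcal A(1)$ is the same shift of $N_a$, together with a map $Z_a\to F_a$ that is nonzero on the bottom cohomology class. These exist, as follows.

* For $ko\langle8j\rangle$, take the bottom cell.
* For $ko\langle8j+2\rangle$, take a minimal cell structure. In relative degrees at most $4$, the cohomology has basis $1$, $Sq^1$, $Sq^2$, $Sq^2Sq^1$, $Sq^2Sq^2$, $Sq^4$. Take the four lowest cells and one cell of relative degree $4$ on which $Sq^2Sq^2$ is nonzero.
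* For $\Sigma^mH\mathbb F_2$, take a finite spectrum realising $\mathcal A(1)$ [DM].

Let $\iota\colon Z\to F$ be the wedge of these maps. Then
$$H^*(ko\wedge Z)=\mathcal A\otimes_{\mathcal A(1)}H^*Z$$
has the same finite dimension as $H^*F$ in each degree. All the summands are cyclic. Hence $\iota^*\colon H^*F\to H^*Z$ and the restriction $H^*(ko\wedge Z)\to H^*Z$ are both isomorphisms on $\mathcal A$-indecomposables.

*Step 3: the splitting.* Consider the map over $K$
$$\psi\colon\ \mathsf k\wedge Z\xrightarrow{1\wedge\sigma\iota}\mathsf k\wedge MSpin\wedge\mathcal Y\xrightarrow{e\wedge1}\mathsf M\wedge\mathcal Y\xrightarrow{pT_K}\mathsf F .$$
In the base fibre, its restriction to $Z$ is $pT\sigma\iota\simeq\iota$. By Step 2, $\psi^*\colon H^*F\to H^*(ko\wedge Z)$ is an isomorphism on indecomposables. It is therefore surjective, and hence bijective by the dimension count.

So $\psi$ is a 2-local equivalence on the base fibre. Since $K$ is connected, it is an equivalence on every fibre. It therefore induces an isomorphism on twisted homology, and $pT_K$ induces a surjection. ∎

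## 6. Proofs of the main results

**Theorem A.** By Theorem 5.1, $[M_1]-[M_0]\in\mathcal U$. If $o[M_0]=0$, then also $[M_0]\in\mathcal U$. Apply Proposition 3.3. ∎

**Corollary B.** Here $B=BSO$, and the target of $o$ is $H_d(\mathrm{pt})=0$. ∎

**Corollary C.** Case (1) is immediate from Theorem A.

In case (3), the Rosenberg index of a psc manifold vanishes [RS], so $o[M]=0$ and Theorem A applies. For the example, note that the cofibre of $ko\to KO$ has homotopy groups only in degrees at most $-4$. Hence $ko_d(B\pi)\to KO_d(B\pi)$ is injective when $\operatorname{cd}\pi\le d+4$.

In case (2), we show that $\mathcal U$ maps onto $H_d(B\pi;\mathbb Z^\tau)$. Then $\mathcal U=\Omega_d^\xi$ by Theorem 5.1, and Proposition 3.3 applies.

For $\pi=\mathbb Z/2$, this homology group is zero or generated by $\mathbb{RP}^d$. For periodic $\pi$, the group $H_d(B\pi)$ is generated by the images of the Sylow subgroups, which are cyclic or generalised quaternion. Their homology vanishes in positive even degrees.

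In odd degrees, the homology of a cyclic group is generated by a lens space. For a quaternion group $\Gamma$ and $d=4j-1$, it is generated by $S(\mathbb H^j)/\Gamma$. For $d\equiv1\pmod4$, periodicity identifies it with $H_1$, compatibly with subgroups, so it comes from cyclic subgroups. Since $d\ge5$, Corollary 4.5(3) covers all these space forms. ∎

**Theorem D.** The products $M_i\times Y$ have the same normal 2-type and dimension at least $6$. Both carry units by Proposition 4.2. Apply Proposition 3.3. ∎

**Remark.** Two recent preprints, which are not used above, enlarge Corollary C. By [MWXYZ, Theorem 1.3], a spin psc manifold with torsion-free $\pi$ has zero class in $KO_d(B\pi)$. By [OA], an oriented psc manifold has zero class in $H_d(B\pi;\mathbb Q)$. Granting these results, Theorem A gives the Ebert–Wiemeler conjecture for all spin manifolds with $\operatorname{cd}\pi\le d+4$, and for all orientable totally non-spin manifolds with $H_d(B\pi;\mathbb Z)$ torsion-free.
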